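# NP-Hardness of Approximation for Biased CSPs and Densest $k$-Subgraph

Claude

*Autonomous unpublished manuscript*

## Abstract

Ghoshal and Lee determined the approximability of Boolean CSPs in which the ones of a labeling may carry at most a $\mu$ fraction of the weight. Their hardness results assume the Small Set Expansion Hypothesis (SSEH). We remove this hypothesis, at a cost in the exponent of $\mu$.

We prove that Densest-$k$-Subgraph with $k=\mu n$ is NP-hard to approximate within $\mu^{1/120}$ for every small constant $\mu$. It is therefore NP-hard to approximate within every constant factor. For hypergraphs of arity $r$ we prove NP-hardness within $\mu^r(r/\mu)^{O(\sqrt r)}$, which gives the optimal exponent up to a factor $1-o_r(1)$. As a consequence, the characterization of bias independent predicates holds without SSEH. The main tool is a quasi-random PCP of polynomial size.

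## 1 Introduction

A $\mu$-biased CSP with predicate $\psi:\{0,1\}^r\to\{0,1\}$ consists of weighted Boolean variables and a list of $\psi$-constraints. The goal is to satisfy as many constraints as possible with a labeling of relative weight at most $\mu$. For the AND predicate and uniform weights, this is Densest-$k$-SubHypergraph ($\mathsf{D}k\mathsf{SH}_r$) with $k=\lfloor\mu n\rfloor$. The case $r=2$ is Densest-$k$-Subgraph ($\mathsf{D}k\mathsf{S}$).

Ghoshal and Lee [GL22] studied the best ratio $\alpha_{\le\mu}(\psi)$ achievable in polynomial time, allowing algorithms to exceed the budget by a fixed factor $1+\eta<2$. Let $i^*$ be the largest Hamming weight of an inclusion-minimal string accepted by $\psi$. If $i^*\le1$, they show that $\psi$ is *bias independent*, meaning that the ratio stays bounded away from zero as $\mu\to0$. If $i^*\ge2$, they give an $\Omega_r(\mu^{i^*-1}\log(1/\mu))$-approximation and prove that it is optimal up to factors depending on $r$, under SSEH. This leaves a basic question.

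> ▷ *Is it NP-hard to achieve a ratio independent of $\mu$ when $i^*\ge2$? If so, how fast must the ratio decay?*

For $\psi=\mathsf{AND}_2$, a positive answer requires NP-hardness of $\mathsf{D}k\mathsf{S}$ within every constant factor, which is a long-standing open problem.

### 1.1 Our Main Results

Write $\delta_\mu(H)$ for the largest fraction of the hyperedges of $H$ induced by $\lfloor\mu n\rfloor$ vertices. All our reductions are deterministic, and $\mu$ is a rational constant.

**Theorem 1.1.** *For every sufficiently small $\mu>0$, it is NP-hard to approximate $\mathsf{D}k\mathsf{S}$ with $k=\lfloor\mu n\rfloor$ within a factor $\mu^{1/120}$, even on simple bipartite graphs. The same factor is NP-hard for $\mathsf{D}k\mathsf{SH}_r$ for every $r\ge2$.*

For large arity, the exponent of the trivial $\mu^r$-approximation is nearly optimal. The next theorem also drops the restriction $\mu<2^{-r}$ of [GL22].

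**Theorem 1.2.** *There is an absolute constant $C_1$ such that the following holds for all $r\ge3$, $\mu\in(0,1/2]$ and $\varepsilon>0$. Given a simple $r$-uniform hypergraph $H$, it is NP-hard to distinguish*
$$\textbf{YES Case: }\ \delta_\mu(H)\ge(\mu/r)^{C_1\sqrt r}\qquad\text{from}\qquad\textbf{NO Case: }\ \delta_\mu(H)\le\mu^r+\varepsilon .$$

Together with the algorithms of [GL22], these theorems give the following characterization.

**Theorem 1.3.** *Assume $\mathsf{NP}\not\subseteq\mathsf{BPP}$. A predicate $\psi$ is bias independent if and only if $i^*\le1$. If $i^*\ge2$, then as $\mu\to0$,*
$$\Omega_r\big(\mu^{i^*-1}\log(1/\mu)\big)\le\alpha_{\le\mu}(\psi)\le O_r(\mu^{\kappa}),\qquad\kappa=\max\Big\{\tfrac1{120},\ i^*-C_1\sqrt{i^*}\Big\}.$$
*Against deterministic algorithms, the upper bound needs only $\mathsf P\ne\mathsf{NP}$.*

**Remark.** The ideal statement would be NP-hardness with the exact exponent $i^*-1$. We do not reach it, and it remains known only under SSEH. We do not prove SSEH.

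### 1.2 Related Works

**Hardness under stronger assumptions.** Feige [Fei02] ruled out a PTAS for $\mathsf{D}k\mathsf{S}$ under an average-case assumption. Khot [Kho06] did so assuming that NP has no randomized subexponential algorithms. For this purpose he introduced quasi-random PCPs, and his construction has subexponential size. Every constant factor was ruled out under average-case assumptions [AAMMW11], under SSEH [RS10], and under the Exponential Time Hypothesis [Man17]. Further SSEH-hardness results for globally constrained CSPs appear in [GL23].

**NP-hardness.** OpenAI recently announced a proof of the Unique Games Conjecture and constant-factor hardness of Uniform Sparsest Cut [Ope26]. From intermediate results of the latter work, Rashkovits [Ras26] derived NP-hardness of $\mathsf{D}k\mathsf{S}$ within $1-\delta$ for some fixed $\delta>0$. He also reports a result of the same type by Czupor. These are the strongest earlier NP-hardness results for $\mathsf{D}k\mathsf{S}$ that we know of. Our proof uses none of them.

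**Techniques.** We build on the following earlier ideas.

- Low-degree testing along small-bias directions, analyzed by repeated correction, is due to [BSVW03].
- Our starting problem is the promise rank problem of [GRT26]. Rank-one noise appears in [KS14].
- It is classical that minors are affine along rank-one directions [Bal77].
- Unordered tuples with erased coordinates come from [RST12], and hiding a few test rounds among many comes from [FK00].
- The grid pattern in Theorem 1.2 is the graph test of [ST00]. The passage from a PCP to a bipartite graph follows [Fei02, Kho06].

For recent related algebraic constructions, see [Mao26, ABSSW26].

## 2 Overview

The difficulty in reducing to $\mathsf{D}k\mathsf{SH}$ is that a solution may spend its whole budget on a small part of the instance. A quasi-random PCP prevents this: in the NO case its queries behave like independent samples against every set. Our construction has two layers.

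**An outer verifier with low-degree proofs.** We want a space $V$ of polynomial size with an expanding family of lines, along which honest proofs have bounded degree. Reed–Muller codes of bounded degree are too long for this. Instead we take a space of $O(\log n)\times O(\log n)$ matrices spanned by rank-one matrices from an algebraic-geometry code, and we encode messages as combinations of minors. Section 4 gives a local test for membership in any prescribed subspace of messages. Its auxiliary tables are determined by the message. Thus, in the NO case, every nonzero proof that passes the test encodes a matrix of high rank.

**From the outer verifier to quasi-randomness.** A query is an unordered multiset of pairs $(z,y)$. Its honest value is $\sum\langle y,G(z)\rangle$, where $G$ is the outer proof. Most pairs come from random lines, and they make any two queries nearly independent. A constant number of pairs run the outer tests, and one further pair tests the rank.

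A function of the multiset cannot tell which pairs are which. We use this to show that each of its large Fourier coefficients acts on the special pairs through a single outer proof. That proof either fails the outer tests or has high rank. In both cases its contribution is negligible.

## 3 Preliminaries

Throughout, $q$ is a prime, $\mathbb F=\mathbb F_q$, and $\mathrm e(a)=\exp(2\pi\mathrm ia/q)$. Distance means relative Hamming distance. A distribution is *explicit* if it is uniform on a list computable in polynomial time. The symbol $C_0$ denotes a large absolute constant.

A distribution $\mathcal U$ on an $\mathbb F$-vector space $V$ is *$\lambda$-biased* if $|\mathbb E_{u\sim\mathcal U}\,\mathrm e(\xi(u))|\le\lambda$ for every nonzero linear form $\xi$. Products of $\lambda$-biased distributions are $\lambda$-biased. A nonzero linear form vanishes on $u\sim\mathcal U$ with probability at most $\lambda_1:=1/q+\lambda$. For uniform $z\in V$, $u\sim\mathcal U$, real functions $h,h'$ and distinct $s,s'\in\mathbb F$, Fourier expansion gives
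$$|\mathrm{Cov}(h(z+su),h'(z+s'u))|\le\lambda\|h\|_2\|h'\|_2,\tag{1}$$
$$\mathrm{Var}_{z,u}\big(\mathbb E_{s\in\mathbb F}\,h(z+su)\big)\le\lambda_1\|h\|_2^2.\tag{2}$$

Let $\Sigma$ be an $\mathbb F$-vector space. A function $G:V\to\Sigma$ has *degree at most $d$ along $u$* if $s\mapsto G(z+su)$ is a polynomial of degree at most $d$ for every $z$. In the next two lemmas, $\mathcal U$ is $\lambda$-biased, $\lambda\le1/q$, $d\ge1$ and $q\ge C_0d^2$.

**Lemma 3.1 (Distance).** *Suppose $G\not\equiv0$ has degree at most $q/10$ along a set of directions of probability at least $9/10$. Then $G$ is nonzero on at least half of $V$.*

*Proof.* Let $h$ indicate the support of $G$, and let $\rho=\mathbb Eh$. The degree bound gives $\mathbb E[h(z)\,\mathbb E_sh(z+su)]\ge0.81\rho$. The left side equals $\mathbb E[(\mathbb E_sh(z+su))^2]$, which is at most $\rho^2+\lambda_1\rho$ by (2). Hence $\rho\ge1/2$. ∎

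**Lemma 3.2 (Low-degree test).** *Let $\delta_u(G)$ be the distance from $G$ to the functions of degree at most $d$ along $u$. Suppose $\delta:=\mathbb E_u\delta_u(G)\le1/(8000(d+1))$. Then $G$ is within distance $8\delta$ of a function that has degree at most $d$ along a set of directions of probability at least $19/20$.*

**Lemma 3.3 (Promise rank; see [GRT26]).** *Fix $q$ and $K\ge2$. A 3CNF formula can be mapped in polynomial time to a linear space $\mathcal C$ of square matrices over $\mathbb F$ with the following properties. If the formula is satisfiable, $\mathcal C$ contains a matrix of rank one. Otherwise every nonzero matrix in $\mathcal C$ has rank at least $K$.*

We prove these two lemmas in Appendices A and B.

We use one result on algebraic-geometry codes [GS96, SAKSD01]. For every square prime power $Q$ and every $i\ge1$, there is a function field over $\mathbb F_Q$ of genus at most $Q^{i/2}$ with $N_i=(\sqrt Q-1)Q^{i/2}$ rational places besides a rational place $P_\infty$. Generator matrices for the evaluation codes of $\mathcal L(aP_\infty)$, $a<N_i$, can be computed in time polynomial in $N_i$.

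**Lemma 3.4.** *For all $q$ and $\lambda>0$ there is a finite extension $\mathbb K$ of $\mathbb F$ with the following property. Given $m$, one can compute in polynomial time vectors $g_1,\dots,g_N\in\mathbb K^m$ such that:*

- *$N=O_{q,\lambda}(m)$, and the list includes the standard basis;*
- *every quadratic form vanishes either on all the $g_i$ or on at most $\lambda N$ of them.*

*Proof.* Take $Q=|\mathbb K|$ a square with $\sqrt Q\ge1+4/\lambda$, and take the first level with $N\ge4m/\lambda$. Let $\mathfrak g$ be its genus, so $2(m+\mathfrak g)\le\lambda N$. By Riemann–Roch, $\mathcal L((m+\mathfrak g)P_\infty)$ contains $m$ independent functions. Let $g_i$ be their values at the $i$-th place. A quadratic form in these functions lies in $\mathcal L(2(m+\mathfrak g)P_\infty)$, so it is zero or has at most $\lambda N$ zeros. The $g_i$ span $\mathbb K^m$, and a change of basis puts the standard basis among them. ∎

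## 4 The Outer Verifier

A *curve* is a map $\tau\mapsto(z(\tau),y(\tau))$ from $\mathbb F^*$ to $V\times\Sigma$. A function $G:V\to\Sigma$ *passes it at degree $d$* if $\tau\mapsto\langle y(\tau),G(z(\tau))\rangle$ agrees on $\mathbb F^*$ with a polynomial of degree at most $d$. Our alphabet is $\Sigma=\mathbb F^{L\times L}\times\mathbb F^3$, and $A_G$ denotes the matrix component of $G$.

**Theorem 4.1.** *Let $d\ge1$, $q\ge C_0d^2$ and $\varepsilon_1>0$. There are $L$ and $C$, independent of $\lambda$, such that the following holds for every $\lambda\in(0,1/q]$. A 3CNF formula can be mapped in polynomial time to a space $V$, an explicit $\lambda$-biased distribution $\mathcal U$ on $V$, and an explicit distribution on curves in which each $z(\tau)$ is uniform on $V$. Moreover:*

- ***Completeness.** If the formula is satisfiable, there is a $G$ that passes every curve at degree $8$ and has degree at most $8$ along every $u\in\operatorname{supp}\mathcal U$. It is nonzero on at least half of $V$, and $\operatorname{rank}A_G(z)\le1$ for all $z$.*
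- ***Soundness.** Suppose the formula is unsatisfiable and $G$ passes all but a $\gamma\le1/C$ fraction of the curves at degree $d$. Then $G$ is within distance $C\gamma$ of some $G^*$ such that either $G^*\equiv0$ or*
$$\Pr_{z\in V,\ \alpha\in\mathbb F^L}\big[\alpha^{\mathsf T}A_{G^*}(z)=0\big]\le\varepsilon_1 .$$

### 4.1 Encoding by Minors

Choose $K\ge2$ with $q^{-K}\le\varepsilon_1/2$, and let $\mathcal C$ be given by Lemma 3.3. Let $b$ be the least even integer such that, for $m=b^2/2$, the number $\binom m{m/2}$ is at least the side length of the matrices in $\mathcal C$. Then $m$ is logarithmic in the input size. After padding with zeros, we index rows and columns by the sets $I\subset[m]$ of size $m/2$.

Take $g_1,\dots,g_N$ from Lemma 3.4, and let $V_0$ be the $\mathbb K$-span of the matrices $g_ig_i^{\mathsf T}$. It has polynomial size and contains the diagonal matrix units. Let $\mathcal U_0$ be the distribution of $c\,g_ig_i^{\mathsf T}$ for uniform $c\in\mathbb K$ and $i\in[N]$.

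Every nonzero $\mathbb F$-linear form on $V_0$ is the trace of a nonzero $\mathbb K$-linear form $\xi$. Its bias under $\mathcal U_0$ is $\Pr_i[\xi(g_ig_i^{\mathsf T})=0]\le\lambda$. So $\mathcal U_0$ is $\lambda$-biased.

Fix an $\mathbb F$-linear map $\vartheta:\mathbb K\to\mathbb F$ with $\vartheta(1)=1$. Consider functions $f=\vartheta\circ P$ on $V_0$, where $P$ is a $\mathbb K$-linear combination of minors. Let $\partial_vf$ be $\vartheta$ applied to the formal derivative of $P$ in direction $v$. This is a function of the same kind, and it is $\mathbb F$-linear in $v$. Minors are affine along rank-one directions, so
$$f(x+su)=f(x)+s\,\partial_uf(x)\qquad(u\in\operatorname{supp}\mathcal U_0,\ s\in\mathbb F).\tag{3}$$
In particular, $\partial_uf$ is constant along $u$. These directions span $V_0$, so $\partial_vf$ depends only on the function $f$. We extend $\partial$ by the product rule to sums of products of such functions in separate variables.

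For $I\subseteq[m]$, put $E_I(x)=\vartheta(\det x_{I,I})$, so that $E_\emptyset=1$. If $\partial_j$ is the derivative along the $j$-th diagonal unit, then
$$\partial_jE_I=E_{I\setminus\{j\}}\ \text{ for }j\in I,\qquad\partial_jE_I=0\ \text{ for }j\notin I.\tag{4}$$
Hence the $E_I$ with $|I|=m/2$ are linearly independent. We encode a matrix $M$ by
$$\widetilde M(x,x')=\sum_{I,I'}M_{II'}E_I(x)E_{I'}(x').$$

### 4.2 The Tests

Let $L\ge3$ be a constant, fixed at the end of Section 4.4. A point of $V$ is
$$z=(x_1,x_1',\dots,x_L,x_L';\ p,v,B,B').$$
The $2L$ *matrix blocks* $x_a,x_a'$ range over $V_0$, and we write $w_a=(x_a,x'_a)$. The four *linear blocks* are $p\in\mathbb F^{\{0,\dots,2m\}}$, $v\in V_0^4$ and $B,B'\in\mathbb F^{b\times b}$. We regard $v$ as a direction for $(w_1,w_3)$. Each block has dimension $O(m)$, so $V$ has polynomial size. The distribution $\mathcal U$ is the product of $\mathcal U_0$ on the matrix blocks and the uniform distribution on the linear blocks.

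For $j\in[m]$, let $v_j\in V_0^4$ be the $j$-th diagonal unit placed in both $x_1$ and $x_3$. Let $v_{m+j}$ be the same unit placed in both $x_1'$ and $x_3'$. We identify $[2m]$ with $[b]^2$ and write $j=(j_1,j_2)$.

Fix a linear projection $\Pi$ from all matrices onto $\mathcal C$. With $\mathbf e_{II'}$ denoting a matrix unit, define
$$\Lambda(w_2,w_3)=\sum_{I,I'}\widetilde{\Pi\mathbf e_{II'}}(w_2)\,E_{[m]\setminus I}(x_3)\,E_{[m]\setminus I'}(x_3').$$

**Honest proofs.** For $M\in\mathcal C$, put $U_0=\widetilde M(w_1)\Lambda(w_2,w_3)$ and $U_j=\partial_{v_j}U_{j-1}$ for $j\in[2m]$. The honest proof $G=(A,U,W,W')$ is
$$A_{aa'}=\widetilde M(x_a,x'_{a'}),\qquad U=\sum_{j=0}^{2m}p_jU_j,\qquad W=\sum_{j=0}^{2m}p_j\,\partial_vU_j,$$
$$W'=\sum_{i,j\in[2m]}B_{j_1i_1}B'_{j_2i_2}\,\partial_{v_i}U_{j-1}.$$
The *arguments* of $A_{11}$ are the two blocks of $w_1$. The arguments of $U$, $W$ and $W'$ are $w_1,w_2,w_3$ together with $p$, $(p,v)$ and $(B,B')$, respectively.

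We describe each curve by the expression $\langle y(\tau),G(z(\tau))\rangle$. An equality $F(z)=\pm F'(z')$ between components is represented by the curve with expression $F(z)$ at $\tau=1$ and $\pm F'(z')$ elsewhere. Since $d<q-2$, this curve is passed exactly when the equality holds.

> **The curve test.** Choose $z\in V$ uniformly, and choose one of the following $O(L^2)$ types uniformly. Each choice of component, block or pair $(a,a')$ counts as a separate type.
>
> **T0.** $\langle y,G(z+\tau u)\rangle$, with $u\sim\mathcal U$ and $y\in\Sigma$ uniform.
>
> **T1.** The following equalities.
> (a) Each of $A_{11},U,W,W'$ is unchanged by a uniform translation of the blocks that are not its arguments.
> (b) $A_{aa'}(z)=A_{11}(\pi z)$, where $\pi$ swaps $x_1$ with $x_a$ and $x_1'$ with $x'_{a'}$.
> (c) Each of $U,W,W'$ changes sign when one of its linear arguments does.
>
> **T2.** $\tau F(z+h/\tau)$, where $F\in\{U,W,W'\}$ and $h$ is uniform in one linear argument of $F$.
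>
> **T3.** $(U+\tau W)(z+u/\tau-\hat u/\tau^2)$. Here $u\sim\mathcal U_0$ lies in one of $x_1,x_1',x_3,x_3'$, and $\hat u$ is the same direction placed in the block $v$.
>
> **T4.** $\tau(W'-W)(z+h/\tau)$. For uniform $\xi,\xi',\eta,\eta'\in\mathbb F^b$, the translation $h$ has
> $$p=\textstyle\sum_j\xi_{j_1}\eta_{j_2}\mathbf e_{j-1},\quad v=\sum_i\xi'_{i_1}\eta'_{i_2}v_i,\quad B=\xi\xi'^{\mathsf T},\quad B'=\eta\eta'^{\mathsf T}.$$
>
> **T5.** $(U-\tau W')(z+h/\tau)$. For uniform $\xi,\eta\in\mathbb F^b$, the translation $h$ has
> $$p=\textstyle\sum_j\xi_{j_1}\eta_{j_2}\mathbf e_j,\quad B=\operatorname{diag}\xi,\quad B'=\operatorname{diag}\eta.$$
>
> **T6.** $(U-\tau^{-1}\Lambda A_{11})(z+\mathbf e_0/\tau)$ and $(U-\tau^{-1}A_{22})(z+\mathbf e_{2m}/\tau)$, with the translations in the block $p$.

Unspecified blocks of a translation are zero. We call the random choices other than $z$ and the type the *parameter* of the curve.

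### 4.3 Completeness

Take the honest proof of a rank-one matrix $M\in\mathcal C$. Each component is a sum of products of at most eight factors that are affine along the directions of $\mathcal U$. So it has degree at most $8$ along them, and it passes T0. The matrix $A(z)$ has rank at most one. By Lemma 3.1, $A_{11}$ is nonzero on at least half of $V$.

Tests T1 and T2 are immediate. By (3), the expression in T3 equals $U(z)+\tau W(z)+\partial_uW(z)$. In T4 and T5 the only possible negative power is $\tau^{-1}$, and its coefficient vanishes by the definition of $W'$. The first test in T6 holds by the definition of $U_0$.

For the second test in T6, expand $U_{2m}$ by the product rule. Each term applies the derivatives in some set $J\subseteq[m]$ to $x_1$ and those in $[m]\setminus J$ to $x_3$, and likewise for $x_1'$ and $x_3'$. By (4), only terms with $|J|=m/2$ survive. They give
$$U_{2m}=\sum_{I,I'}M_{II'}\,\widetilde{\Pi\mathbf e_{II'}}(w_2)=\widetilde M(w_2)=A_{22}.$$

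### 4.4 Soundness

In this section, $O(\cdot)$ hides constants depending only on $q,d,L$. We take $C$ large in terms of these.

**Step 1: Decoding.** Suppose $G$ does not have degree at most $d$ on some line. Then it does not on that line with some single point removed, because two punctured copies of the line share more than $d$ points. For that base point, T0 fails for at least half of the choices of $y$. Hence $\mathbb E_u\delta_u(G)=O(\gamma)$. Lemma 3.2 gives a function $G^*$ at distance $O(\gamma)$ from $G$ that has degree at most $d$ along $19/20$ of the directions.

Fix a type and a parameter. Passing the curve means that certain functions
$$R(z)=\sum_\tau c_\tau\langle y_\tau(z),G^*(\phi_\tau z)\rangle$$
vanish at $z$. Here the $\phi_\tau$ are affine bijections. They have at most two distinct linear parts, and each of these preserves $\mathcal U$. Also $y_\tau$ has degree at most $4$ along $\operatorname{supp}\mathcal U$. So $R$ has degree at most $d+4$ along $9/10$ of the directions.

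By Lemma 3.1, either $G^*$ passes for all $z$ or it fails for at least half of them. In the second case, $G$ fails for at least a quarter of them. Therefore, **for each type and at least 99% of its parameters, $G^*$ passes for all $z$.** Call these parameters *good*, and write $G^*=(A,U,W,W')$.

**Step 2: Linear structure.** The translations that leave a function unchanged form a subgroup. So T1 shows that each component depends only on its arguments, and that $A_{aa'}=A_{11}(x_a,x'_{a'})$.

We use the following fact twice.

$(\ast)$ *A translation-invariant space of functions $\mathbb F\to\mathbb F$ that contains a polynomial of degree $e<q$ contains all polynomials of degree at most $e$.*

This holds because taking a difference lowers the degree by exactly one.

Consider the functions $g$ such that $\tau g(c+1/\tau)$ has degree at most $d$ on $\mathbb F^*$ for every $c$. They form a translation-invariant space. It does not contain the squaring function, since $\tau^{-1}=\tau^{q-2}$. By $(\ast)$, test T2 forces $F$ to be affine along every good $h$.

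For an arbitrary $h$ in the same block, choose $h'$ such that $h'$, $h+h'$ and $h-h'$ are good. Then
$$2F(z+h)+2F(z-h)=\sum_{\pm,\pm}F(z\pm h\pm h')=4F(z).$$
Together with T1(c), this shows that $F$ is additive in that block, and hence linear.

Let $U_j$ and $W_j(v)$ denote $U$ and $W$ at $p=\mathbf e_j$. In T4, T5 and T6, the coefficient of $\tau^{-1}$ must vanish for good parameters. In T4 and T5 this coefficient is multilinear in the parameter. A nonzero multilinear form in at most four vectors is nonzero with probability at least $(1-1/q)^4$, so the coefficient vanishes identically. Substituting basis vectors gives
$$W'=\sum_{i,j}B_{j_1i_1}B'_{j_2i_2}W_{j-1}(v_i),\qquad U_j=W_{j-1}(v_j),\tag{5}$$
$$U_0=A_{11}(w_1)\Lambda,\qquad U_{2m}=A_{11}(w_2).\tag{6}$$

**Step 3: The proof is an encoding.** Let $\Theta$ be a linear functional on functions of $w_2$. We apply it to our tables with the other blocks held fixed.

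*Claim. If $\Theta U_0\equiv0$, then $\Theta U$, $\Theta W$ and $\Theta W'$ all vanish.*

Suppose $\Theta U_j\equiv0$. Take a good $u$ in T3, set $p=\mathbf e_j$ and $v=0$, and apply $\Theta$. For $g=\Theta W_j(\hat u)$, we find that $\tau^{-1}g(w+u/\tau)$ has degree at most $d$ for every $w=(w_1,w_3)$. On a line in direction $u$, this condition defines a translation-invariant space that does not contain the constant $1$. So $g\equiv0$ by $(\ast)$.

Thus the linear map $\hat u\mapsto\Theta W_j(\hat u)$ vanishes for 99% of $u\sim\mathcal U_0$ in each of the four blocks. Since $\mathcal U_0$ is $\lambda$-biased, the map is zero. If $j<2m$, then (5) gives $\Theta U_{j+1}\equiv0$. Induction on $j$ and the first identity in (5) prove the claim.

Now let $\Theta$ annihilate $\{\widetilde M:M\in\mathcal C\}$. Then $\Theta\Lambda\equiv0$, so the claim and (6) give $\Theta A_{11}=0$. Hence $A_{11}=\widetilde M$ for some $M\in\mathcal C$. If $M=0$, then $U_0\equiv0$, the claim applies to every $\Theta$, and $G^*\equiv0$.

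**Step 4: Rank.** Otherwise $\operatorname{rank}M\ge K$. With $\mathbf E(x)=(E_I(x))_{|I|=m/2}$, we have
$$A_{aa'}(z)=\mathbf E(x_a)^{\mathsf T}M\,\mathbf E(x'_{a'}).$$
By Lemma 3.1 on $V_0$, the vector $\mathbf E(x)$ avoids any given proper subspace with probability at least $1/2$. So, while the rows $\mathbf E(x_a)^{\mathsf T}M$ span fewer than $K$ dimensions, each new row increases the dimension with probability at least $1/2$. The same argument then applies to the columns.

For $L$ large in terms of $K$ and $\varepsilon_1$, it follows that $\operatorname{rank}A(z)\ge K$ with probability at least $1-\varepsilon_1/2$. Therefore $\Pr[\alpha^{\mathsf T}A(z)=0]\le\varepsilon_1/2+q^{-K}\le\varepsilon_1$. This proves Theorem 4.1. ∎

## 5 A Quasi-Random PCP of Polynomial Size

Let $S\subset\mathbb F$ be a set of *players*, and let $Y\subseteq\mathbb F^S$ be a linear space that contains the constants. Call $R\subseteq S$ *separated* if, for each $s\in R$, there are two functions in $Y$ whose supports intersect within $R$ exactly in $\{s\}$. Put
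$$\mathcal K=\operatorname{span}\{s\mapsto s^ew(s):\ w\in Y,\ 0\le e\le8\}.$$

**Theorem 5.1.** *Let $r\ge3$, $q\ge C_0r^2$, $|S|\le q/(r+1)$ and $\varepsilon>0$. A 3CNF formula can be mapped in polynomial time to an explicit joint distribution of queries $(X_s)_{s\in S}$ with the following properties.*

- ***Completeness.** If the formula is satisfiable, there is a set $T$ of queries with $\Pr[X_s\in T]\le2/q$ for each $s$, and*
$$\Pr[X_s\in T\text{ for all }s\in S]\ge q^{-\dim\mathcal K-1}.$$
- ***Soundness.** If the formula is unsatisfiable, then for every separated $R$ of size $r$ and all $[0,1]$-valued functions $f_s$,*
$$\Big|\mathbb E\prod_{s\in R}f_s(X_s)-\prod_{s\in R}\mathbb Ef_s(X_s)\Big|\le\varepsilon.$$

### 5.1 The PCP Verifier

We start from the instance given by Theorem 4.1.

> **The verifier.** All slots are sampled independently.
>
> 1. **Main slots.** For each $i\in[t]$, choose a uniform $z_i\in V$ and $u_i\sim\mathcal U$. Choose $y_i:S\to\Sigma$ whose coordinates are independent uniform elements of $Y$. Player $s$ receives $(z_i+su_i,\ y_i(s))$.
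> 2. **Test slots.** Repeat $\ell$ times. Choose a curve, and choose $a\in\mathbb F$, $c\in\mathbb F^*$ and $s_0\in\mathbb F\setminus S$ uniformly. Player $s$ receives $(z(\tau_s),\ a\,y(\tau_s))$, where $\tau_s=c(s-s_0)$.
> 3. **Noise slot.** Choose $z\in V$, $\alpha\in\mathbb F^L$ and $\beta_s\in\mathbb F^L$ for $s\in S$, independently and uniformly. Player $s$ receives $(z,\ \alpha\beta_s^{\mathsf T})$, where the last three coordinates of $\Sigma$ are set to zero.
> 4. The query $X_s$ is the **unordered multiset** of the pairs $(z,y)$ with $y\ne0$ that player $s$ received.

For each single player, the $t+\ell+1$ points received are independent and uniform in $V$.

**Parameters of the Reduction.** We choose the constants in the following order.

- $\theta=\varepsilon/(8r)$, $J=q^{\lceil\theta^{-2}\rceil}$, $\delta=\varepsilon/(10rJ^r)$ and $\rho=\delta/(r^3J^2)$.
- $\ell_0$ satisfies $16\delta^{-2}(1-\rho/2)^{\ell_0}\le\delta$.
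- $L$ and $C$ are given by Theorem 4.1 with $d=r-2$ and $\varepsilon_1=\delta/2$.
- $\gamma>0$ satisfies $Cq^2\gamma<\min\{\delta/2,\ 1/(2\ell_0)\}$, and $\ell$ satisfies $(1-\gamma)^\ell\le\delta$.
- Finally, $t$ is sufficiently large, and then $\lambda$ is sufficiently small.

We write $o(1)$ for errors that the last two choices make arbitrarily small, uniformly in the formula and in the functions $f_s$. All parameters are constants, so the reduction runs in polynomial time.

### 5.2 Completeness Analysis

Let $G$ be the honest outer proof. Put $\varphi(X)=\sum_{(z,y)\in X}\langle y,G(z)\rangle$ and $T=\varphi^{-1}(0)$. The value $\varphi(X_s)$ is uniform unless $G$ vanishes on all $t$ main points of player $s$. So $\Pr[X_s\in T]\le1/q+2^{-t}\le2/q$.

Consider the vector $(\varphi(X_s))_{s\in S}$. Every main slot and every test slot contributes an element of $\mathcal K$. Since $A_G(z)$ has rank at most one, the noise slot has $\alpha^{\mathsf T}A_G(z)=0$ with probability at least $1/q$. In that case it contributes zero.

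Condition on this event and on all choices except the $y_i$ and the scalars $a$. The vector is then a linear image of a uniform vector, and it lies in $\mathcal K$. So it is zero with probability at least $q^{-\dim\mathcal K}$.

### 5.3 Lemmas for the Soundness Analysis

Fix a function $f$ from multisets to $[0,1]$. For a sequence of points $x\in V^n$ and for $y\in\Sigma^n$, let $f_x(y)$ be the value of $f$ on the multiset $\{(x_i,y_i):y_i\ne0\}$. Define
$$\hat f_x(\sigma)=\mathbb E_y\,f_x(y)\,\mathrm e(-\langle y,\sigma\rangle).$$
These coefficients are unchanged when $x$ and $\sigma$ are permuted together, and $\sum_\sigma|\hat f_x(\sigma)|^2\le1$.

For $x\in V^t$ and extra pairs given by $z\in V^k$ and $y'\in\Sigma^k$, put
$$a_\sigma(x;z,y')=\mathbb E_{y\in\Sigma^t}f_{(x,z)}(y,y')\,\mathrm e(-\langle y,\sigma\rangle)=\sum_{\sigma'\in\Sigma^k}\hat f_{(x,z)}(\sigma,\sigma')\,\mathrm e(\langle y',\sigma'\rangle).\tag{7}$$
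Extra pairs with $y'_j=0$ can be deleted without changing this quantity. In particular, $a_\sigma(x;z,0)=\hat f_x(\sigma)$.

We associate with each $(x,\sigma)$ an outer proof $G_{x,\sigma}:V\to\Sigma$. Set $G_{x,0}\equiv0$. For $\sigma\ne0$ and a single point $z$, let $G_{x,\sigma}(z)$ be an element $g\in\Sigma$ that minimizes
$$\max_{y'\in\Sigma}\big|a_\sigma(x;z,y')-\hat f_x(\sigma)\,\mathrm e(\langle y',g\rangle)\big|.$$
The first lemma says that this one proof describes the effect of any constant number of extra pairs.

**Lemma 5.2.** *Fix $k$ and $\delta'>0$. With probability $1-o(1)$ over uniform $(x,z)\in V^t\times V^k$, all $\sigma$ and $y'$ satisfy*
$$\Big|a_\sigma(x;z,y')-\hat f_x(\sigma)\prod_{j\le k}\mathrm e\big(\langle y'_j,G_{x,\sigma}(z_j)\rangle\big)\Big|\le\delta'.$$

*Proof.* Put $\nu=\delta'/(2k+1)$ and $\eta=\nu/(2|\Sigma|^k)$. At most $\eta^{-2}$ characters have $|\hat f_{(x,z)}|\ge\eta$, and any two of them differ in some coordinate. By symmetry, we may regard the last $k$ coordinates as a random $k$-subset of all $t+k$. So with probability at least $1-\eta^{-4}k/t$, no two of these characters agree on the first $t$ coordinates. Assume that this holds.

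Given $\sigma$, let $\sigma'$ maximize $|\hat f_{(x,z)}(\sigma,\sigma')|$. The other terms of (7) have total absolute value at most $\nu/2$. Comparing $y'$ with $0$ in (7) gives
$$\big|a_\sigma(x;z,y')-\hat f_x(\sigma)\,\mathrm e(\langle y',\sigma'\rangle)\big|\le\nu\qquad\text{for all }y'.\tag{8}$$
If $\sigma=0$, we may take $\sigma'=0$ because $f\ge0$, and we are done.

Otherwise, apply (8) to vectors $y'$ supported on coordinate $j$. The minimizing property of $G_{x,\sigma}(z_j)$ gives
$$|\hat f_x(\sigma)|\cdot\big|\mathrm e(\langle y'_j,G_{x,\sigma}(z_j)\rangle)-\mathrm e(\langle y'_j,\sigma'_j\rangle)\big|\le2\nu\qquad\text{for all }y'_j.$$
Replacing the $k$ factors in (8) one at a time proves the lemma. ∎

Call $\sigma\in\Sigma^t$ *dense* if at least $\rho t$ of its coordinates are nonzero.

**Lemma 5.3.** *With probability at least $1-\delta$ over $x$, the following holds. For every dense $\sigma$ with $|\hat f_x(\sigma)|\ge\delta$, the proof $G_{x,\sigma}$ is nonzero on at least a $1/(2\ell_0)$ fraction of $V$.*

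*Proof.* Suppose $\sigma$ violates this for $x$. With probability at least $1/2$ over $z\in V^{\ell_0}$, the proof $G_{x,\sigma}$ vanishes on every $z_j$. Suppose also that Lemma 5.2 holds at $(x,z)$ with $\delta'=\delta/2$. Averaging its conclusion over $y'$ gives $|\hat f_{(x,z)}(\sigma,0)|\ge\delta/2$.

At most $4\delta^{-2}$ characters have coefficients this large. By symmetry, the probability that one of them has at least $\rho t$ nonzero coordinates, none among the last $\ell_0$, is at most $4\delta^{-2}(1-\rho/2)^{\ell_0}\le\delta/4$. So a violation has probability at most $\delta/2+o(1)$. ∎

Now fix a separated set $R$ of size $r$ and functions $f_s$ for $s\in R$. Let $x_s\in V^t$ be the sequence of main points of player $s$. Write $\hat f_s(\sigma)$ for the Fourier coefficient of $f_s$ at $x_s$. Let $H_s$ be the span of $\{\sigma:|\hat f_s(\sigma)|\ge\theta\}$, so that $|H_s|\le J$.

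**Lemma 5.4.** *With probability at least $1-\delta-o(1)$, every nonzero tuple $(\sigma_s)\in\prod_{s\in R}H_s$ with $\sum_s\sigma_s=0$ has a dense member.*

*Proof.* In such a tuple, the support of a nonzero member is covered by the supports of the others. So a counterexample yields $s\ne s'$, a nonzero $\sigma\in H_s$ and a non-dense $\sigma'\in H_{s'}$ with
$$|\operatorname{supp}\sigma\cap\operatorname{supp}\sigma'|\ge|\operatorname{supp}\sigma|/r.$$

First suppose that $x_s$ and $x_{s'}$ were independent. We could then permute the coordinates of $H_{s'}$ at random without changing the joint law. By Markov's inequality, the event would have probability at most $J^2r\rho$.

The number of possible values of $H_s$ is bounded in terms of $t$ and $\Sigma$. So by (1), the true joint law of $(H_s,H_{s'})$ is $o(1)$-close to the product law. A union bound over $s,s'$ finishes the proof. ∎

The next lemma converts one relation among all the players into a statement about each of them.

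**Lemma 5.5.** *Suppose that functions $F_s:\mathbb F^*\to\mathbb F$ satisfy $\sum_{s\in R}F_s(c(s-s_0))=0$ for all $c\in\mathbb F^*$ and $s_0\notin S$. Then every $F_s$ has degree at most $r-2$.*

*Proof.* Write $F_s(\tau)=\sum_{e=0}^{q-2}F_{s,e}\tau^e$. Varying $c$ shows that $\sum_sF_{s,e}(s-s_0)^e=0$ for every $e$ and every $s_0\notin S$.

Suppose $r-1\le e<q-|S|$. This polynomial in $s_0$ has more than $e$ roots, so it is zero. Since $q$ is prime, its coefficients give $\sum_sF_{s,e}s^i=0$ for $0\le i\le r-1$. By Vandermonde's determinant, every $F_{s,e}$ is zero.

Suppose $e\ge q-|S|$, and put $j=q-1-e$, so that $1\le j<|S|$. Clearing denominators in $\sum_sF_{s,e}(s-s_0)^{-j}=0$ gives a polynomial in $s_0$ of degree at most $(r-1)j<q-|S|$. It is therefore zero. Evaluating it at $s_0=s$ gives $F_{s,e}=0$. ∎

The last lemma handles the zero character by a replacement argument in the style of [Mos10].

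**Lemma 5.6.** $\ \mathbb E\prod_{s\in R}\hat f_s(0)=\prod_{s\in R}\mathbb E\hat f_s(0)\pm o(1)$.

*Proof.* Let $T_s\subseteq[t]$ contain each index independently with probability $1-1/|\Sigma|$, independently for different $s$. Then $\hat f_s(0)$ is an average over $T_s$ of a symmetric $[0,1]$-valued function $h_s$ of $(x_{s,i})_{i\in T_s}$.

Call an index *private* to $s$ if it lies in $T_s$ and in no other $T_{s'}$. With probability $1-o(1)$, each player has at least $\kappa t$ private indices, where $\kappa>0$ depends only on $r$ and $\Sigma$. Fix such sets $T_s$, and average each $h_s$ over its private points.

Each resulting function has variance at most $1/(\kappa t)$ in any one remaining point, for every fixing of its other points. Indeed, $h_s$ is symmetric in that point and the private points. Its centered one-variable projections on these points are orthogonal and have equal norms, and their squared norms sum to at most $1$.

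Now replace the points $(x_{s,i})_{s\in R}$ by independent uniform points, for one index $i$ at a time. Condition on the other indices, and write each factor as its mean plus a centered function $d_s(x_{s,i})$. We have $|d_s|\le1$ and $\mathbb Ed_s^2\le1/(\kappa t)$.

Only terms with at least two centered factors change. By (1), a term with exactly two is at most $\lambda$ in absolute value. A term with at least three is at most
$$\mathbb E|d_sd_{s'}d_{s''}|\le(\mathbb Ed_s^2d_{s'}^2)^{1/2}(\mathbb Ed_{s''}^2)^{1/2}\le\big((\kappa t)^{-2}+\lambda\big)^{1/2}(\kappa t)^{-1/2}.$$
The total change is at most $2^rt\big((\kappa t)^{-3/2}+\sqrt\lambda\big)=o(1)$. Averaging over the independent sets $T_s$ proves the lemma. ∎

### 5.4 Soundness Analysis

**Restricting to large coefficients.** Fix all main points, all test slots and the noise slot. With probability $1-o(1)$, Lemma 5.2 holds for every player in $R$ with $k=\ell+1$ and $\delta'=\delta$. Assume that it does.

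The value $f_s(X_s)$ is now a function $F_s$ of $y(s)=(y_1(s),\dots,y_t(s))\in\Sigma^t$. Its Fourier coefficients are the numbers $a_\sigma$ in (7). Let $F_s'$ be the average of $F_s$ over the cosets of $H_s^\perp$. Then $F'_s$ is $[0,1]$-valued, and every Fourier coefficient of $F_s-F'_s$ has absolute value at most $\theta+\delta\le2\theta$.

Let $w_1,w_2\in Y$ separate $s$ from the rest of $R$. We may sample $y$ as $y^0+w_1\zeta_1+w_2\zeta_2$, where $y^0$ has the law of $y$ and $\zeta_1,\zeta_2\in\Sigma^t$ are uniform. Every other player in $R$ sees at most one of $\zeta_1,\zeta_2$.

Given $y^0$, replacing $F_s$ by $F_s'$ therefore changes the expected product by
$$\mathbb E\big[(F_s-F_s')\big(y^0(s)+w_1(s)\zeta_1+w_2(s)\zeta_2\big)\,g_1(\zeta_1)\,g_2(\zeta_2)\big]$$
for some functions with $|g_1|,|g_2|\le1$. By Fourier expansion and Cauchy–Schwarz, this is at most $2\theta$ in absolute value. We make the replacement for all $r$ players in turn.

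**Fourier expansion.** Call a tuple $\boldsymbol\sigma\in\prod_sH_s$ *admissible* if $\sum_{s\in R}w(s)\sigma_s=0$ for all $w\in Y$. Admissible tuples have sum zero, and there are at most $J^r$ of them. The expectation of $\prod_sF'_s$ is the sum, over admissible tuples, of the products of the coefficients $a_{\sigma_s}$.

Let $G_s=G_{x_s,\sigma_s}$ be the outer proof defined from $f_s$. These proofs depend only on the main points. Apply Lemma 5.2 to each coefficient, and then average over the test slots and the noise slot. This gives
$$\mathbb E\prod_sf_s(X_s)=\mathbb E\sum_{\boldsymbol\sigma\text{ admissible}}m_{\rm test}^{\,\ell}\,m_{\rm noise}\prod_s\hat f_s(\sigma_s)\ \pm\ \big(2r\theta+rJ^r\delta+o(1)\big),\tag{9}$$
where averaging over $a$ and over the $\beta_s$ yields
$$m_{\rm test}=\Pr\Big[\sum_{s\in R}\langle y(\tau_s),G_s(z(\tau_s))\rangle=0\Big],$$
$$m_{\rm noise}=\Pr_{z,\alpha}\big[\alpha^{\mathsf T}A_{G_s}(z)=0\text{ for all }s\in R\big].$$

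**The zero tuple.** Here both multipliers equal $1$. Lemma 5.2 with $\sigma=0$ gives $\mathbb E\hat f_s(0)=\mathbb Ef_s(X_s)\pm(\delta+o(1))$. By Lemma 5.6, this tuple contributes $\prod_s\mathbb Ef_s(X_s)\pm(r\delta+o(1))$.

**Nonzero tuples.** Outside an event of probability $(r+1)\delta+o(1)$, Lemma 5.4 holds and Lemma 5.3 holds for every player. We claim that every nonzero term of (9) then has absolute value at most $\delta$.

Choose $s$ with $\sigma_s$ dense. The claim is clear if $|\hat f_s(\sigma_s)|<\delta$ or if $m_{\rm test}\le1-\gamma$, so assume that neither holds. Then, for all but a $q^2\gamma$ fraction of the curves, the sum in $m_{\rm test}$ vanishes for every pair $(c,s_0)$. By Lemma 5.5, $G_s$ passes these curves at degree $r-2$.

Theorem 4.1 gives a function $G^*$ within distance $Cq^2\gamma<\min\{\delta/2,1/(2\ell_0)\}$ of $G_s$. Lemma 5.3 rules out $G^*\equiv0$. Hence $m_{\rm noise}\le\varepsilon_1+\delta/2=\delta$, which proves the claim.

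**Putting Things Together.** The nonzero tuples contribute at most $(r+2)J^r\delta+o(1)$. The total error is therefore at most $2r\theta+(3r+2)J^r\delta+o(1)\le\varepsilon$. This proves Theorem 5.1. ∎

## 6 Hardness for $\mathsf{D}k\mathsf{SH}$ and $\mathsf{D}k\mathsf{S}$

A *weighted instance* has a probability distribution on its vertices and one on its hyperedges. The vertex weights are positive multiples of $1/N$ for some polynomially bounded $N$. Its value $\operatorname{val}_\mu$ is the maximum of $\mathbb E_e\prod_{v\in e}f(v)$ over $[0,1]$-valued functions $f$ of mean at most $\mu$. The following standard conversion (compare [CST01]) is proved in Appendix C.

**Lemma 6.1.** *Fix $r$, $\mu$ and $\varepsilon>0$. A weighted $r$-partite $r$-uniform instance can be converted in polynomial time to a simple unweighted $r$-partite hypergraph $H$ with $|\delta_\mu(H)-\operatorname{val}_\mu|\le\varepsilon$.*

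Adding isolated vertices lowers the bias without changing $k$ or the optimum. So hardness at one bias implies the same hardness at every smaller bias.

### 6.1 Proof of Theorem 1.2

Choose a prime $q$ between $\max\{C_0r^2,2/\mu\}$ and twice this number. Let $S$ consist of $r$ elements of $\mathbb F$, placed in distinct cells of a $\lceil\sqrt r\rceil\times\lceil\sqrt r\rceil$ grid. Let $Y$ be spanned by the indicators of the rows and columns. Then $Y$ contains the constants, $S$ is separated, and $\dim\mathcal K\le18\lceil\sqrt r\rceil$.

Apply Theorem 5.1. The vertices are the pairs $(s,X)$, with weight $\Pr[X_s=X]/r$. A random hyperedge is $\{(s,X_s):s\in S\}$.

In the YES case, $T$ has weight at most $2/q\le\mu$. So the value is at least $q^{-18\lceil\sqrt r\rceil-1}=(\mu/r)^{O(\sqrt r)}$.

In the NO case, the means $\mathbb Ef(s,X_s)$ of a feasible $f$ have average at most $\mu$. By soundness and the AM–GM inequality, the value is at most $\mu^r+\varepsilon$.

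Apply Lemma 6.1 with sufficiently small error, and rescale $\varepsilon$. ∎

### 6.2 Proof of Theorem 1.1

Choose a prime $q\in[\frac12\mu^{-1/32},\mu^{-1/32}]$, and put $\omega=q^{-32}$. Thus $\mu\le\omega\le2^{32}\mu$. Let $|S|=\lfloor q/46\rfloor$, and let $Y$ consist of the polynomials of degree at most $22$. Then $\dim\mathcal K\le31$.

Every set of $45$ players is separated. To separate one player, split the other $44$ into two halves and take a polynomial that vanishes exactly on each half. Apply Theorem 5.1 with $r=45$ and $\varepsilon=q^{-45}$.

**The graph.** The left vertices are the outcomes of the verifier, with uniform weights. The right vertices are the pairs $(s,X)$, with weights proportional to $\Pr[X_s=X]$. A random edge joins a random outcome to its query $(s,X_s)$, for uniform $s\in S$.

Give the two sides total weights $m_L$ and $m_R=m_L\omega q/2$, where $m_L+m_R=1$. Set the budget to $\mu_1=2m_L\omega$. Since $m_L\ge1/2$, we have $\mu_1\ge\mu$.

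**Completeness.** At least an $\omega$ fraction of the outcomes have all their queries in $T$. Select these outcomes fractionally, to total measure exactly $\omega$ on the left, and select $T$ on the right. The weight used is at most $m_L\omega+2m_R/q=\mu_1$. The value is $\omega$.

**Soundness.** A feasible $f$ has mean at most $2\omega$ on the left and at most $4/q$ on the right. Put $Z=\sum_{s\in S}f(s,X_s)$, so that $\mathbb EZ\le4|S|/q\le1$.

Let $Z_{45}$ be the sum of $\prod_if(s_i,X_{s_i})$ over ordered $45$-tuples of distinct players. Theorem 5.1 gives
$$\mathbb EZ_{45}\le(\mathbb EZ)^{45}+|S|^{45}\varepsilon\le2.$$
Whenever $Z\ge90$, we have $Z_{45}\ge Z(Z-1)\cdots(Z-44)\ge(Z/2)^{45}$. So for $Z_0=q^{32/45}$ and $q$ large,
$$\mathbb E\big[Z\,\mathbf 1_{Z>Z_0}\big]\le2^{46}Z_0^{-44}=2^{46}\omega Z_0.$$
The value of $f$ is therefore at most
$$\frac{2\omega Z_0+2^{46}\omega Z_0}{|S|}=O\big(\omega q^{-13/45}\big).$$

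The ratio between the two cases is $O(\mu^{13/1440})$. This is less than $\mu^{1/120}/2$ for small $\mu$. Lemma 6.1 and padding prove the statement for graphs.

For $r>2$, add the same $r-2$ new vertices to every edge, increase $k$ by $r-2$, and pad again. ∎

### 6.3 Proof of Theorem 1.3

The lower bound and the case $i^*\le1$ are the algorithmic results of [GL22]. For the upper bound we use their reduction from $\mathsf{D}k\mathsf{SH}$.

Let $\beta$ be a minimal accepted string of weight $i^*\ge2$. Take an $n$-vertex instance of $\mathsf{D}k\mathsf{SH}_{i^*}$ with bias $\mu'=(r-i^*+1)\mu<1/2$, and give its vertices unit weight. Place each hyperedge on the one-positions of $\beta$. Fill the zero-positions with $r-i^*$ new variables, each of weight $n$.

A labeling of relative weight at most $2\mu$ must set the new variables to $0$. By the minimality of $\beta$, it then satisfies exactly the constraints whose hyperedges it induces. The allowed excess in weight changes the optimum by a factor $O_r(1)$, as one sees by passing to a random subset of the permitted size.

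Theorem 1.1 now gives the exponent $1/120$. Theorem 1.2, applied with $\varepsilon=(\mu')^{i^*}$, gives the exponent $i^*-C_1\sqrt{i^*}$ for $i^*\ge3$. We may assume $C_1\ge2$, so this exponent is negative when $i^*=2$. ∎

## Appendix A: Proof of Lemma 3.2

Put $\eta=1/(100(d+1))$. The choice of $C_0$ ensures that $\lambda_1\le\eta^2/320$. Let $G_u$ be obtained from $G$ by replacing it with a nearest polynomial of degree at most $d$ on each line in direction $u$. The set $D_u=\{z:G(z)\ne G_u(z)\}$ has density $\delta_u=\delta_u(G)$.

**A local claim.** Consider the parametrized plane $z+su+tv$. Suppose that each of the following four densities is at most $\eta$:

- the densities of $D_u$ and of $D_v$ on the plane;
- the density of $D_v$ on the row $t=0$;
- the density of $D_u$ on the column $s=0$.

We claim that $G_u(z)=G_v(z)$.

Choose $d+1$ rows on which $D_u\cup D_v$ has density at most $4\eta$. Let $P(s,t)$ have degree at most $d$ in each variable and agree with $G_u$ on these rows. All but a $4(d+1)\eta=1/25$ fraction of the columns avoid $D_u\cup D_v$ in these rows. On each such column, $G_v=P$.

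It follows that $G$ differs from $P$ on at most $1/20$ of the row $t=0$. So $P$ is the unique nearest polynomial on that row, and $G_u(z)=P(0,0)$.

Symmetrically, there is a $P'$ that equals $G_u$ on all but $1/25$ of the rows and satisfies $G_v(z)=P'(0,0)$. The polynomials $P$ and $P'$ agree on at least a $1-2/25-2\eta>2d/q$ fraction of the plane. Hence $P=P'$, which proves the claim.

**Repeated correction.** We maintain a function $G$ and a set $\mathcal G$ of directions, initially all of them. Define the potential $\Phi=\mathbb E_u[\mathbf 1_{\mathcal G}(u)\,\delta_u]$.

In each round, first delete from $\mathcal G$ the directions with $\delta_u>\eta/2$. They have probability at most $2\Phi/\eta$.

Now fix $v\in\mathcal G$. Apply (2) to $\mathbf 1_{D_v}$ and to its average along $v$. By Chebyshev's inequality, each of the two conditions on $D_v$ fails with probability at most $4\lambda_1\delta_v/\eta^2$ over $(z,u)$. The same holds with $u$ and $v$ exchanged. The claim then gives
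$$\mathbb E_{u,v}\big[\mathbf 1_{\mathcal G}(u)\mathbf 1_{\mathcal G}(v)\operatorname{dist}(G_u,G_v)\big]\le16\lambda_1\Phi/\eta^2\le\Phi/20.$$

As long as $\mathcal G$ has probability at least $1/2$, Markov's inequality gives some $v\in\mathcal G$ with
$$\delta_v\le4\Phi\qquad\text{and}\qquad\mathbb E_u\big[\mathbf 1_{\mathcal G}(u)\operatorname{dist}(G_u,G_v)\big]\le\Phi/2.$$
Replace $G$ by $G_v$. This at least halves the potential.

Over all rounds, $G$ moves by at most $8\delta$. The deleted directions have total probability at most $4\delta/\eta\le1/20$, so the condition on $\mathcal G$ always holds. The potential takes only finitely many values, so it eventually reaches zero. ∎

## Appendix B: Proof of Lemma 3.3

Work in the algebra $\mathbb F[x_1,\dots,x_n]/(x_i^2-x_i)$, and write $x_I=\prod_{i\in I}x_i$. For a clause $c$, let $p_c$ be the indicator, of degree at most $3$, that $c$ is violated.

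Consider the linear functionals $\mathcal L$ on polynomials of degree at most $8K$ that satisfy $\mathcal L(p_cf)=0$ for all clauses $c$ and all $f$ of degree at most $8K-3$. Let $\mathcal C$ consist of their moment matrices $(\mathcal L(x_Ix_{I'}))_{|I|,|I'|\le4K}$. Evaluation at a satisfying assignment gives a matrix of rank one.

Suppose the formula is unsatisfiable and $\mathcal L\ne0$. Choose a set $A$ of minimum size $e$ with $\mathcal L(x_A)\ne0$.

If $e\ge K$, restrict the matrix to rows and columns indexed by subsets of $A$ of sizes $\lfloor e/2\rfloor$ and $\lceil e/2\rceil$. This gives a nonzero multiple of a permutation matrix, of size at least $e\ge K$.

Suppose $e<K$. Call a conjunction $p$ of literals *live* if $\mathcal L(p)\ne0$. We show that a live $p$ of degree at most $4K$ has two contradictory live extensions, each by at most three literals.

For each set of at most three variables, some assignment to that set extends $p$ to a live conjunction. If no two such assignments conflicted, they would all be restrictions of one global assignment. Since $\mathcal L(p\,p_c)=0$ for every clause $c$, that assignment would satisfy the formula, a contradiction.

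Start from $x_A$ and split $K-1$ times. This yields pairwise contradictory live conjunctions $p_1,\dots,p_K$ of degree less than $4K$. The matrix $(\mathcal L(p_ip_j))$ is diagonal and nonsingular. So the moment matrix has rank at least $K$. ∎

## Appendix C: Proof of Lemma 6.1

First split each vertex into copies of weight $1/N$, and let a random hyperedge choose independent uniform copies of its vertices. This preserves $\operatorname{val}_\mu$. Let $p_e$ denote the resulting hyperedge probabilities.

Next replace each vertex by a copy of $\mathbb F_P^2$, where $P$ is a prime. For each hyperedge $e$, include the tuples $(a_1,\dots,a_r)$ from its $r$ copies that satisfy $\langle a_1,a_2\rangle\in\{0,\dots,\lfloor p_eP\rfloor-1\}$.

For all sets $A,A'\subseteq\mathbb F_P^2$ and every $c\ne0$, Parseval's identity gives
$$\big|\mathbb E\,\mathbf 1_A(a_1)\mathbf 1_{A'}(a_2)\exp(2\pi\mathrm ic\langle a_1,a_2\rangle/P)\big|\le1/P.$$
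The indicator of a subset of $\mathbb F_P$ has Fourier $\ell_1$-norm at most $\sqrt P$. So a vertex set with density $f(v)$ in the copy of each $v$ induces
$$P^{2r}\Big(p_e\prod_{v\in e}f(v)\pm O(P^{-1/2})\Big)$$
of the tuples included for $e$.

There are at most $N^r$ hyperedges $e$. Also, any $f$ can be rounded down to multiples of $P^{-2}$ with a loss of at most $rP^{-2}$ in value. Taking $P$ to be a sufficiently large constant times $N^{2r}/\varepsilon^2$ proves the lemma. ∎
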